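\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amssymb, amsfonts}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ddb}{i\partial\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}
\newtheorem{step}{Step}

\begin{document}

\title[A Liouville theorem for complete Calabi-Yau metrics]{A Liouville theorem for complete Calabi-Yau metrics \\ on product manifolds and fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for any closed Calabi-Yau manifold $Y$, every complete Ricci-flat K\"ahler metric on $\C^m \times Y$ is a product up to an automorphism. No comparison with a model metric is assumed. More generally, every holomorphic foliation with compact leaves on a complete Ricci-flat K\"ahler manifold is parallel. Nonnegative Ricci curvature suffices if the leaves have vanishing first Chern class. For all $m \geq 1$ and all $Y$ of positive dimension, we show by example that completeness cannot be dropped.
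\end{abstract}
\maketitle
\thispagestyle{empty}

\section{Introduction}\label{s:intro}

Our first theorem classifies the complete Ricci-flat K\"ahler metrics on $\C^m \times Y$ in terms of those on the two factors. All manifolds are connected, $m \geq 1$, and $n = \dim_\C Y \geq 1$.

\begin{mtheorem}\label{liouville}
Let $Y$ be a closed K\"ahler manifold and let $\omega$ be a complete Ricci-flat K\"ahler form on $\C^m \times Y$. Then:

{\rm (1)} The restriction of $\omega$ to $\{z\} \times Y$ is a Ricci-flat K\"ahler form $\omega_Y$ independent of $z$.

{\rm (2)} There are a unique holomorphic map $\ell: \C^m \to H^{0,1}(Y)$ with $\ell(0) = 0$ and a unique complete Ricci-flat K\"ahler form $\omega'$ on $\C^m$ such that $T_\ell^*\omega = \omega' + \omega_Y$. Here $T_\ell$ is given by \eqref{e:trans}.

{\rm (3)} If $m = 1$, or if $\omega \geq c\,\omega_{\C^m}$ for some $c > 0$, then $\omega' = S^*\omega_{\C^m}$ for some $S \in {\rm GL}(m,\C)$.
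\end{mtheorem}

Here $\omega_{\C^m}$ is the standard flat form, and we do not distinguish forms on the factors from their pullbacks. The automorphisms $T_\ell$ are those of \cite{Hein}, except that $\ell$ need not be linear. To define them, suppose that $\Ric(\omega_Y) \geq 0$. By the Bochner formula, the harmonic representative of any $\xi \in H^{0,1}(Y)$ is parallel, so it equals $\xi^\sharp \,\lrcorner\, \omega_Y$ for a parallel $(1,0)$-vector field $\xi^\sharp$. The flows of these fields give a holomorphic and isometric action $y \mapsto y + \xi^\sharp$ of $H^{0,1}(Y)$ on $Y$, and we put
\begin{align}\label{e:trans}
T_\ell(z,y) = (z, y + \ell(z)^\sharp).
\end{align}

Hein \cite{Hein} proved that $T_\ell^*\omega = S^*\omega_{\C^m} + \omega_Y$, with $\ell$ linear, under the assumption that
\begin{align}\label{e:equiv}
C^{-1}(\omega_{\C^m} + \omega_Y) \leq \omega \leq C(\omega_{\C^m} + \omega_Y).
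\end{align}
This result is used in the regularity theory of collapsing Calabi-Yau metrics \cite{HT}. C.~Li, J.~Li and X.~Zhang \cite{LLZ} found a shorter proof based on P.~Li's mean value theorem for bounded subharmonic functions. Their proof also covers solutions to $\omega^{m+n} = (\omega_{\C^m}+\omega_Y)^{m+n}$ with $\Ric(\omega_Y) \geq 0$, again assuming \eqref{e:equiv}. Theorem \ref{liouville} and its proof contain both results (see Remark \ref{rk:llz}). In fact, the degenerate one-sided bound $\omega \geq c\,\omega_{\C^m}$ already implies completeness, so by (3) it is enough to force a flat factor.

All pairs $(\ell,\omega')$ in (2) obviously occur. For $m \geq 2$, the form $\omega'$ need not be flat \cite{LeB,YLi3}, so (3) does require an extra hypothesis. Which hypotheses force $\omega'$ to be flat is a question about $\C^m$ alone; see \cite{CL,HS} for recent progress under growth conditions on the potential.

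It turns out that the base need not be $\C^m$, and the complex structure need not be a product. Let $f: X \to Z$ be a \emph{fibration}, by which we mean a proper surjective holomorphic submersion with connected fibers $X_z$, and let $m = \dim_\C Z$, $n = \dim_\C X_z$. We say that a K\"ahler form $\omega$ on $X$ has \emph{split volume form} if $Z$ is covered by open sets $U$ with holomorphic trivializations $f^{-1}(U) \cong U \times Y$ in which $\omega^{m+n}$ is the product of a volume form on $U$ and a volume form on $Y$.

\begin{mtheorem}\label{splitting}
Let $(X,\omega)$ be a complete K\"ahler manifold with $\Ric(\omega) \geq 0$.

{\rm (1)} Let $f: X \to Z$ be a fibration. Assume that $c_1(X_z) = 0$ in $H^2(X_z,\R)$, or that $\omega$ has split volume form. Then there are a complete K\"ahler form $\omega_Z$ on $Z$, a closed K\"ahler manifold $(Y,\omega_Y)$, and an action of $\pi_1(Z)$ on $Y$ by holomorphic isometries, such that over $Z$,
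$$(X,\omega) \cong (\tilde{Z} \times Y, \tilde\omega_Z + \omega_Y)/\pi_1(Z).$$
Here $(\tilde Z, \tilde\omega_Z)$ is the universal cover of $(Z,\omega_Z)$.

{\rm (2)} Every nonsingular holomorphic foliation of $X$ whose leaves are compact with vanishing real first Chern class is $\omega$-parallel.

If $\Ric(\omega) = 0$, then the conditions on the first Chern class hold automatically.
\end{mtheorem}

The last sentence follows from adjunction, because the normal bundle of a leaf is flat. For compact $X$ with trivial canonical bundle, Tosatti and Zhang \cite{TZ} proved that all fibrations of $X$ are holomorphic fiber bundles, and our first step adapts their argument. Singular fibers cannot be allowed in Theorem \ref{splitting}, as the nonflat gravitational instantons of \cite{Hein12} show. The assumption in (1) cannot be omitted either: take a product of complete positively curved metrics on $\C \times \mathbb{P}^1$ and perturb it slightly on a compact set. Our last theorem shows that completeness is also needed.

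\begin{mtheorem}\label{incomplete}
For every closed Ricci-flat K\"ahler manifold $(Y,\omega_Y)$ and every $m \geq 1$ there is a Ricci-flat K\"ahler form $\omega$ on $\C^m \times Y$ that does not become a product under any automorphism. If $m \geq 2$, then we can arrange that $\omega^{m+n} = (\omega_{\C^m} + \omega_Y)^{m+n}$.
\end{mtheorem}

Let us explain the idea behind Theorem \ref{liouville}. The proofs in \cite{Hein,LLZ} work with the subharmonic functions $|dz^j|_\omega^2$ and $|\partial_{z^j}|^2_\omega$. They use \eqref{e:equiv} to know that these functions are bounded and that large geodesic balls are comparable to sets of the form $\{|z| < r\} \times Y$. Neither property is available to us. We work instead with the function $w$ defined on each fiber by
\begin{align}\label{e:w-intro}
\omega|_{\{z\}\times Y} + \ddb w = \omega_Y, \quad \int_{\{z\} \times Y} w\,\omega_Y^n = 0,
\end{align}
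where $\omega_Y$ is the Ricci-flat form in the class of the fibers. The Monge-Amp\`ere equation turns out to imply that $w$ is $\omega$-subharmonic. If $w$ were bounded, then its averages over large balls would converge to $\sup w$. If in addition these balls were unions of fibers, then it would follow that $\sup w = 0$, hence $w = 0$. We have no bound on the diameters of the fibers. However, a theorem of Y.~Li \cite{YLi} says that the distance function of \emph{any} K\"ahler metric in a fixed class is exponentially integrable with respect to a fixed volume form. Since $\omega^{m+n}$ does induce a fixed volume form on the fibers, and since volumes grow polynomially, balls are close enough to unions of fibers to prove both that $w$ is bounded and that it vanishes.

Section \ref{s:outline} divides the argument into six steps, and Section \ref{s:details} contains their proofs.

\section{Outline}\label{s:outline}

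In Steps \ref{1}--\ref{5}, $(X,\omega)$ is complete with $\Ric(\omega) \geq 0$, and $f: X \to Z$ is a fibration. We write $dV = \omega^{m+n}$ and $\nu = f_*dV$. There are unique smooth volume forms $\mu_z$ of mass $1$ on the fibers, depending smoothly on $z$, such that
\begin{align}\label{e:fubini}
\int_X g\,dV = \int_Z \biggl(\int_{X_z} g\,d\mu_z\biggr) d\nu(z)
\end{align}
for all measurable $g \geq 0$.

\begin{step}\label{1}
Show that if $c_1(X_z) = 0$, then $\omega$ has split volume form. The main point is that $f$ is locally trivial, which follows from a Schwarz lemma for the variation of Hodge structure of $f$. After this step we assume that $\omega$ has split volume form.
\end{step}

\begin{step}\label{2}
By Yau's theorem \cite{Yau}, there is a unique K\"ahler form $\eta_z \in [\omega|_{X_z}]$ with $\eta_z^n$ proportional to $\mu_z$. Define $w: X \to \R$ by
\begin{align}\label{e:w}
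\omega|_{X_z} + \ddb (w|_{X_z}) = \eta_z, \quad \int_{X_z} w\,d\mu_z = 0.
\end{align}
In a trivialization $U \times Y$ that splits the volume form, with $U$ a ball, $\mu_z$ and $[\omega|_{X_z}]$ are independent of $z$. Hence $\eta_z = \omega_Y$ is independent of $z$ as well, and $w$ is smooth. Moreover, $\Ric(\omega_Y) = \Ric(\omega)|_{\{z\}\times Y} \geq 0$. Since $Z$ is connected, all the $(X_z,\eta_z)$ are isomorphic to one fixed K\"ahler manifold $(Y,\omega_Y)$. We then prove two facts about $\eta = \omega + \ddb w$.
\end{step}

\subsubsection*{Step 2.1} After changing the trivialization by some $T_\ell$, we have $\eta = \beta + \omega_Y$ for a form $\beta$ on $U$.

\subsubsection*{Step 2.2} The form $\eta$ is K\"ahler and $\eta^{m+n} \geq \omega^{m+n}$. Consequently, $w$ is $\omega$-subharmonic. It is also bounded from below.

\begin{step}\label{3}
Show that on each fiber, the function $\rho = {\rm dist}_\omega(p,\cdot)$ is exponentially concentrated around its $\mu_z$-average, with constants independent of $z$. This is essentially \cite[Thm 4.1]{YLi}.
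\end{step}

\begin{step}\label{4}
Deduce a Liouville theorem: a nonnegative subharmonic function on $X$ with the same average on every fiber is constant. This replaces all uses of \eqref{e:equiv}.
\end{step}

\begin{step}\label{5}
Conclude that $w = 0$, so that $\omega = \eta$ is a product locally over $Z$. This gives Theorems \ref{liouville} and \ref{splitting}(1). The argument also works on the local finite covers of a foliation with compact leaves, which gives Theorem \ref{splitting}(2).
\end{step}

\begin{step}\label{6}
For Theorem \ref{incomplete}, solve the Monge-Amp\`ere equation on $\C \times Y$ with a logarithmic pole at one point of $\{0\} \times Y$, and pull back by a map whose image avoids this fiber.
\end{step}

\section{Proofs}\label{s:details}

We keep the notation of Section \ref{s:outline}, and we write $\Delta_\omega = \tr_\omega \ddb$.

\subsection{Splitting of the volume form} We begin with Step \ref{1}. The method is that of \cite[\S 3]{TZ}, but we apply the Schwarz lemma on $X$ because we do not yet have a complete metric on $Z$.

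\begin{proposition}\label{p:volume}
If the fibers of $f$ have vanishing real first Chern class, then $\omega$ has split volume form.
\end{proposition}

\begin{proof}
Fix one fiber. By \cite{Be}, it has an unramified cover of some finite degree $d$ with trivial canonical bundle. For every $z$, let $\hat{X}_z \to X_z$ be the finite Galois cover defined by the intersection of all subgroups of $\pi_1(X_z)$ of index at most $d$. Over any ball $U \subset Z$ these covers form a fibration $\hat{X}_U \to U$ with K\"ahler total space. The Hodge numbers of $\hat{X}_z$ are therefore constant, so $h^{n,0}(\hat{X}_z) = 1$ for all $z$. Since $c_1(\hat{X}_z) = 0$, a nonzero holomorphic $n$-form $\Omega_z$ on $\hat{X}_z$ has no zeros.

Let $\mathcal{E} = \bigoplus_{p+q=n} H^{p,q}_{prim}(\hat{X}_z)$ be the Hodge bundle over $U$, polarized by the class of $\omega$ and equipped with the Hodge metric. Cup product with the Kodaira-Spencer class defines a holomorphic $1$-form $\theta$ with values in ${\rm End}(\mathcal{E})$. Pull $\mathcal{E}$ and $\theta$ back to $f^{-1}(U)$ and write $\theta_j$ for the components of $\theta$ in an $\omega$-unitary frame. The $\theta_j$ are nilpotent, and by Griffiths's formulas \cite{Gr}, which express the flatness of the Gauss-Manin connection, we have
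$$[\theta_j,\theta_k] = 0, \quad R^{\mathcal E}_{j\bar{k}} = -[\theta_j,\theta_k^*].$$
Near any point of $Z$, two choices of $\hat{X}_U$ are isomorphic as covers of $X$. Hence $e = \sum_j |\theta_j|^2$ is a globally defined smooth function on $X$. The Bochner formula, $\Ric(\omega) \geq 0$, and the Jacobi identity give
$$\Delta_\omega e \geq \sum_{j,k} \langle [[\theta_k,\theta_k^*],\theta_j],\theta_j\rangle = \sum_{j,k} |[\theta_k^*,\theta_j]|^2 \geq c e^2$$
for some constant $c > 0$. For the last inequality, note that a nilpotent normal matrix is zero, so by compactness $|[A^*,A]|/|A|^2$ has a positive lower bound on nonzero nilpotent matrices of a given size. The function $v = (1+e)^{-1/2}$ therefore satisfies
$$\frac{c}{2}\Bigl(\frac{e}{1+e}\Bigr)^2 \leq 3|\partial v|^2 - v\Delta_\omega v.$$
The Omori-Yau maximum principle \cite{Yau75} gives a sequence of points along which $v \to \inf v$, $|\partial v| \to 0$ and $\liminf \Delta_\omega v \geq 0$. Thus $e = 0$.

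Contraction with $\Omega_z$ is an isomorphism $H^1(\hat{X}_z, T\hat{X}_z) \cong H^{n-1,1}(\hat{X}_z)$. So the Kodaira-Spencer map of $\hat{X}_U \to U$ vanishes identically, and $h^1(\hat{X}_z,T\hat{X}_z)$ is constant. Decompose the direct image of $\mathcal{O}_{\hat{X}_U}$ on $f^{-1}(U)$ as $\mathcal{O} \oplus \mathcal{V}$. Then
$$H^1(\hat{X}_z, T\hat{X}_z) = H^1(X_z,TX_z) \oplus H^1(X_z, TX_z \otimes \mathcal{V}),$$
compatibly with Kodaira-Spencer classes. Both summands have upper semicontinuous dimension, hence constant dimension. Therefore the Kodaira-Spencer map of $f$ vanishes and $h^1(X_z,TX_z)$ is constant. By \cite[Thm 4.6]{Ko} and \cite{FG}, such a family is locally holomorphically trivial.

Finally, consider a trivialization $U \times Y$ and let $\omega_Y$ be any Ricci-flat K\"ahler form on $Y$. Write $\omega^{m+n} = \exp(-h)\,\omega_{\C^m}^m \wedge \omega_Y^n$. Then $\ddb h = \Ric(\omega) \geq 0$, so $h$ is constant on each of the compact fibers. Thus the volume form splits.
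\end{proof}

\subsection{A subharmonic potential} The next two propositions are Steps \ref{2}.1 and \ref{2}.2. The first one is related to the construction of $\ell$ in \cite{Hein}.

\begin{proposition}\label{p:normal}
Let $U$ be a ball centered at $0 \in \C^m$, or $U = \C^m$. Let $(Y,\omega_Y)$ be a closed K\"ahler manifold with $\Ric(\omega_Y) \geq 0$. Let $\eta$ be a closed real $(1,1)$-form on $U \times Y$ that restricts to $\omega_Y$ on every fiber. Then there is a unique holomorphic map $\ell: U \to H^{0,1}(Y)$ with $\ell(0) = 0$ such that $T_\ell^*\eta = \beta + \omega_Y$ for some closed real $(1,1)$-form $\beta$ on $U$.
\end{proposition}

\begin{proof}
Decompose
$$\eta = \omega_Y + \sum_j (dz^j \wedge \alpha_j + d\bar{z}^j \wedge \bar\alpha_j) + i\sum_{j,k} h_{j\bar{k}}\, dz^j \wedge d\bar{z}^k,$$
where the $\alpha_j$ are $(0,1)$-forms on $Y$ depending on $z$. The coefficients of $dz^j$, $dz^j \wedge dz^k$ and $dz^j \wedge d\bar{z}^k$ in the equation $d\eta = 0$ give
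$$d_Y\alpha_j = 0, \quad \partial_{z^j}\alpha_k = \partial_{z^k}\alpha_j, \quad i\,d_Yh_{j\bar{k}} = \partial_{\bar{z}^k}\alpha_j - \partial_{z^j}\bar\alpha_k.$$
By the first equation, $\bar\alpha_j$ is a holomorphic $1$-form on each fiber, so $\alpha_j$ is harmonic and hence parallel. In the third equation, the left-hand side is then exact and the right-hand side is harmonic, so both vanish. Thus $h_{j\bar{k}}$ depends only on $z$, and $\partial_{\bar{z}^k}\alpha_j = 0$ by type. By the second equation, there is a unique holomorphic map $\ell: U \to H^{0,1}(Y)$ with $\ell(0) = 0$ and $\partial_{z^j}\ell = -\alpha_j$.

Locally, $Y$ splits off a flat factor with coordinates $\zeta^a$ such that the $\partial_{\zeta^a}$ form a basis of the globally defined parallel $(1,0)$-vector fields and $\omega_Y = \frac{i}{2}\sum d\zeta^a \wedge d\bar\zeta^a + \omega''$. If $\lambda: U \to H^{0,1}(Y)$ is holomorphic and $\lambda^\sharp = \sum \lambda^a \partial_{\zeta^a}$, then $\lambda = \frac{i}{2}\sum \lambda^a d\bar\zeta^a$ and
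$$T_\lambda^*\omega_Y = \omega_Y + \sum_j (dz^j \wedge \partial_{z^j}\lambda + d\bar{z}^j \wedge \overline{\partial_{z^j}\lambda}) + \frac{i}{2}\sum_a d\lambda^a \wedge d\bar\lambda^a.$$
Among maps with $\lambda(0) = 0$, the form $\eta - T_\lambda^*\omega_Y$ is therefore pulled back from $U$ if and only if $\lambda = -\ell$. Applying $T_\ell^*$ finishes the proof.
\end{proof}

\begin{proposition}\label{p:subharmonic}
The function $w$ of \eqref{e:w} satisfies $\Delta_\omega w \geq 0$ and $\inf_X w > -\infty$.
\end{proposition}

\begin{proof}
Work in a trivialization $U \times Y$ that splits the volume form. Each $T_\ell$ acts on the fibers by isometries of $\omega_Y$, so it preserves this splitting. By Proposition \ref{p:normal} we may then assume that
$$\omega = \beta + \omega_Y - \ddb w, \quad \omega^{m+n} = Q(z)(\omega_{\C^m} + \omega_Y)^{m+n}$$
for some positive function $Q$ on $U$. Let $\mu$ be the normalized volume form of $\omega_Y$. We identify $(1,1)$-forms on $U$ with Hermitian matrices by means of $\omega_{\C^m}$. Let $A(z,y) > 0$ be the matrix of $\omega|_{U \times \{y\}}$, and let $F(z,\cdot) = (\omega|_{\{z\}\times Y})^n/\omega_Y^n$. Since $\int_Y w(z,\cdot)\,d\mu = 0$ for all $z$, and since $\omega|_{\{z\}\times Y}$ is cohomologous to $\omega_Y$, we have
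$$\int_Y A(z,\cdot)\,d\mu = \beta(z), \quad \int_Y F(z,\cdot)\,d\mu = 1.$$
In particular, $\beta > 0$. The determinant of a positive Hermitian block matrix is at most the product of the determinants of its diagonal blocks, so $Q \leq F\det A$. We take logarithms, integrate over $Y$, and use the concavity of $\log$ and $\log\det$ to obtain
\begin{align}\label{e:jensen}
\log Q \leq \int_Y \log F\,d\mu + \int_Y \log\det A\,d\mu \leq \log\det\beta.
\end{align}
This says that the K\"ahler form $\eta = \beta + \omega_Y$ satisfies $\eta^{m+n} \geq \omega^{m+n}$. By the arithmetic-geometric mean inequality,
$$\Delta_\omega w = \tr_\omega\eta - (m+n) \geq 0.$$

For the lower bound, note that on each fiber $w$ has mean value zero and $\Delta_{\omega_Y} w \leq n$. The Green's function of $(Y,\omega_Y)$ is bounded from below, so Green's formula gives $w \geq -C(Y,\omega_Y)$.
\end{proof}

\subsection{Concentration of the distance function} For Step \ref{3} we need the following version of \cite[Thm 4.1]{YLi}. The proof is Y.~Li's, and we include it because it is short.

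\begin{proposition}\label{p:JN}
Let $(Y,\omega_Y)$ be a closed K\"ahler manifold with normalized volume form $\mu$. There are constants $\alpha, C > 0$ with the following property. If $\tilde\omega \in [\omega_Y]$ is a K\"ahler form and $g: Y \to \R$ is $1$-Lipschitz with respect to $\tilde\omega$, with $\mu$-average $\underline{g}$, then
$$\int_Y e^{\alpha|g - \underline{g}|}\,d\mu \leq C.$$
\end{proposition}

\begin{proof}
Almost everywhere we have $|dg|^2_{\omega_Y} \leq \tr_{\omega_Y}\tilde\omega$, and $\int_Y \tr_{\omega_Y}\tilde\omega\,d\mu = n$. Hence $\|g - \underline{g}\|_{L^2} \leq C$ by the Poincar\'e inequality of $\omega_Y$.

Cover $Y$ by finitely many coordinate unit balls $D$ whose charts contain the closed concentric balls of radius $3$. Since $\tilde\omega$ is closed and positive, Lelong's monotonicity formula says that $r^{2-2n}\int_{B_r(x)} \tilde\omega \wedge \omega_{\C^n}^{n-1}$ is nondecreasing in $r \leq 2$ for all $x \in D$. At $r = 2$ it is bounded by $C\int_Y \tilde\omega \wedge \omega_Y^{n-1}$, which is independent of $\tilde\omega$. By the Cauchy-Schwarz inequality, it follows that
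$$\int_{D \cap B_r} |dg| \leq Cr^{2n-1}$$
for all Euclidean balls $B_r$. By the John-Nirenberg inequality in the form \cite[Thm 7.21]{GT}, this implies $\int_D e^{\alpha|g - g_D|} \leq C$, where $g_D$ is the Euclidean average of $g$ over $D$. The $L^2$ bound gives $|g_D - \underline{g}| \leq C$, and we sum over the balls $D$.
\end{proof}

Fix $p \in X$, let $\rho = {\rm dist}_\omega(p,\cdot)$, and let $\underline\rho(z) = \int_{X_z}\rho\,d\mu_z$. The restriction of $\rho$ to $X_z$ is $1$-Lipschitz with respect to $\omega|_{X_z} \in [\eta_z]$, and $(X_z,\eta_z,\mu_z) \cong (Y,\omega_Y,\mu)$. Therefore
\begin{align}\label{e:tail}
\mu_z(\{|\rho - \underline\rho(z)| \geq t\}) \leq Ce^{-\alpha t} \quad \text{for all } z \in Z,\ t \geq 0.
\end{align}

\subsection{A Liouville theorem for subharmonic functions} We now carry out Step \ref{4}. Write $B(r) = \{\rho < r\}$ and $V(r) = \int_{B(r)}dV$. We use three standard consequences of completeness and $\Ric(\omega) \geq 0$. The first is the Bishop-Gromov inequality $V(2r) \leq 4^{m+n}V(r)$. The second is the mean value inequality of Li and Schoen \cite[Thm 2.1]{LS} with exponent $\frac{1}{2}$: for all nonnegative subharmonic functions $u$ and all $r > 0$,
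\begin{align}\label{e:LS}
\sup_{B(r/2)} u^{1/2} \leq \frac{C}{V(r)}\int_{B(r)} u^{1/2}\,dV.
\end{align}
The third is P.~Li's theorem \cite{PLi} (also stated in \cite[Thm 1.2]{LLZ}): for all bounded subharmonic functions $u$,
\begin{align}\label{e:PLi}
\lim_{r\to\infty}\frac{1}{V(r)}\int_{B(r)} u\,dV = \sup_X u.
\end{align}

\begin{proposition}\label{p:liouville}
Let $u \geq 0$ be a smooth $\omega$-subharmonic function on $X$ such that $\int_{X_z} u\,d\mu_z = a$ for all $z \in Z$, where $a$ is a constant. Then $u = a$.
\end{proposition}

\begin{proof}
If $X$ is compact, this follows from the maximum principle, so assume that it is not. Let $Z_r = \{z \in Z : \underline\rho(z) < r\}$ and $W(r) = \nu(Z_r)$.

We first compare $W$ with $V$. If $z \in Z_r$, then $\mu_z(B(2r)) \geq \frac{1}{2}$ by Markov's inequality. So \eqref{e:fubini} gives
\begin{align}\label{e:WV}
W(r) \leq 2V(2r).
\end{align}
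In particular $W$ grows at most polynomially, and hence $\int_Z e^{-\alpha\underline\rho/4}\,d\nu < \infty$. If $z \notin Z_{2r}$, then $\underline\rho(z) - r \geq \frac{1}{2}\underline\rho(z)$, so $\mu_z(B(r)) \leq Ce^{-\alpha\underline\rho(z)/2}$ by \eqref{e:tail}. It follows that
\begin{align}\label{e:eps}
\epsilon(r) := \int_{Z \setminus Z_{2r}} \mu_z(B(r))^{1/2}\,d\nu(z) \leq C\int_{Z\setminus Z_{2r}} e^{-\alpha\underline\rho/4}\,d\nu \to 0 \quad \text{as } r \to \infty.
\end{align}
By \eqref{e:fubini} again, $V(r) \leq W(2r) + \epsilon(r)$. Together with \eqref{e:WV} and volume doubling, this shows that for all sufficiently large $r$,
\begin{align}\label{e:comparable}
C^{-1}V(2r) \leq W(r) \leq W(2r) \leq CV(r).
\end{align}

Next we show that $u$ is bounded. The Cauchy-Schwarz inequality on each fiber gives
$$\int_{X_z \cap B(r)} u^{1/2}\,d\mu_z \leq a^{1/2}\mu_z(B(r))^{1/2}.$$
Integrating separately over $Z_{2r}$ and over its complement, we find that for large $r$,
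$$\int_{B(r)} u^{1/2}\,dV \leq a^{1/2}(W(2r) + \epsilon(r)) \leq Ca^{1/2}V(r).$$
Letting $r \to \infty$ in \eqref{e:LS} yields $s := \sup_X u < \infty$.

Finally we show that $s = a$. For $z \in Z_r$ we have $\mu_z(X_z \setminus B(2r)) \leq Ce^{-\alpha r}$ by \eqref{e:tail}. Since $0 \leq s - u \leq s$, this gives
$$(s-a)W(r) = \int_{f^{-1}(Z_r)}(s-u)\,dV \leq \int_{B(2r)}(s-u)\,dV + Cse^{-\alpha r}W(r).$$
The last integral is $o(V(2r))$ by \eqref{e:PLi}, hence $o(W(r))$ by \eqref{e:comparable}. Dividing by $W(r)$ and letting $r \to \infty$, we obtain $s \leq a$. So $u \leq a$ everywhere, and $u$ has average $a$ on every fiber. Thus $u = a$.
\end{proof}

\subsection{The splitting theorems} We can now complete Step \ref{5}.

\begin{proof}[Proof of Theorem \ref{splitting}(1)]
By Proposition \ref{p:volume}, $\omega$ has split volume form in both cases. By Proposition \ref{p:subharmonic}, we can apply Proposition \ref{p:liouville} to $u = w - \inf_X w$. Hence $w$ is constant, and so $w = 0$. By Proposition \ref{p:normal}, $Z$ is covered by balls $U$ with holomorphic trivializations $f^{-1}(U) \cong U \times Y$ in which $\omega = \beta_U + \omega_Y$.

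A transition map $(z,y) \mapsto (z,g_z(y))$ between two such trivializations is an isometry, so it preserves the orthogonal complement of the fibers. Thus $g_z$ is a holomorphic isometry of $(Y,\omega_Y)$ that is locally constant in $z$, and the forms $\beta_U$ patch together to a K\"ahler form $\omega_Z$. This form is complete because $f$ is a Riemannian submersion. A bundle with locally constant transition maps is the quotient of $\tilde{Z} \times Y$ by its monodromy action, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
We have $c_1(Y) = 0$, and the last paragraph of the proof of Proposition \ref{p:volume} shows that the volume form splits in the given global trivialization. As above, $w = 0$, which is (1). Proposition \ref{p:normal} with $U = \C^m$ and $\eta = \omega$ now gives $T_\ell^*\omega = \omega' + \omega_Y$ for unique $\ell$ and $\omega'$. As a factor of a complete Ricci-flat product, $\omega'$ is complete and Ricci-flat. This is (2).

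If $m = 1$, then $\omega'$ is complete and flat. Its developing map is then a biholomorphism of $\C$, hence affine. If $\omega \geq c\,\omega_{\C^m}$, then $\omega' \geq c\,\omega_{\C^m}$ because $T_\ell$ preserves $\omega_{\C^m}$. The function $-\log((\omega')^m/\omega_{\C^m}^m)$ is plurisubharmonic and bounded above on $\C^m$, so it is constant. Therefore $\omega'$ is uniformly equivalent to $\omega_{\C^m}$ with constant determinant. By the theorem of Riebesehl and Schulz \cite{RS}, such a form has constant coefficients. This proves (3).
\end{proof}

\begin{rk}\label{rk:llz}
Suppose only that $\omega$ is complete on $\C^m \times Y$ with $\Ric(\omega) \geq 0$, and that $\omega^{m+n}$ is a product of volume forms on the factors. Then the same proof gives (1) and (2), with Ricci-flatness replaced by nonnegativity of the Ricci curvature. It also gives (3) if $\omega \geq c\,\omega_{\C^m}$. If \eqref{e:equiv} holds, then in addition the mixed terms $\alpha_j = -\partial_{z^j}\ell$ of $\omega$ are bounded, so $\ell$ is linear. This recovers the Liouville theorems of \cite{Hein,LLZ}.
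\end{rk}

\begin{proof}[Proof of Theorem \ref{splitting}(2)]
If all leaves of a holomorphic foliation on a K\"ahler manifold are compact, then they all have finite holonomy \cite{EMS,Ho}; see also \cite{Pe}. By Reeb's local stability theorem, each leaf then has a saturated neighborhood with a finite unramified Galois cover $X'$ on which the lifted foliation is given by a fibration $X' \to U$. Here $U$ is a ball on which the deck group acts linearly and effectively. The union $X^\circ$ of the leaves with trivial holonomy is thus the complement of a proper analytic subset of $X$. It is connected, dense and of full measure, and the foliation defines a fibration $X^\circ \to Z^\circ$.

Construct the function $e$ of Proposition \ref{p:volume} on $X^\circ$ and on each $X'$, using the same integer $d$. This is possible because all the fibers involved are deformations of the fibers of $X^\circ \to Z^\circ$. Over $X^\circ$, the function on $X'$ is the pullback of the function on $X^\circ$. By density it is invariant under the deck group, so $e$ extends smoothly to $X$, and $\Delta_\omega e \geq ce^2$ holds on $X$. Hence $e = 0$, and $\omega$ has split volume form on $X^\circ$ and on each $X'$.

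In the same way, $w$ extends from $X^\circ$ to a smooth subharmonic function on $X$ that is bounded from below. The estimate \eqref{e:tail} holds for all $z \in Z^\circ$. The proof of Proposition \ref{p:liouville} uses the fibration only to compute integrals by \eqref{e:fubini}, so it is unaffected by the null set $X \setminus X^\circ$. Thus $w = 0$. By Proposition \ref{p:normal}, $\omega$ is a product on each $X'$ locally over $U$, so the foliation is parallel.
\end{proof}

\subsection{Incomplete metrics} Step \ref{6} rests on the following proposition. Its proof applies Yau's estimates for degenerate volume forms \cite{Yau} on a sequence of closed manifolds.

\begin{proposition}\label{p:pole}
Let $(Y,\omega_Y)$ be a closed Ricci-flat K\"ahler manifold, let $y_0 \in Y$, and put $N = n+1$, $\omega_P = \omega_\C + \omega_Y$. There is a K\"ahler form $\omega_*$ on $(\C \times Y) \setminus \{(0,y_0)\}$ with $\omega_*^N = \omega_P^N$ such that $\omega_*|_{\{z\} \times Y}$ is not Ricci-flat for any sufficiently small $z \neq 0$.
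\end{proposition}

\begin{proof}
Let $\pi: M \to \C \times Y$ be the blowup of $(0,y_0)$, with exceptional divisor $E$, and let $K = \pi^{-1}(\{|z| \leq 1\} \times Y)$. Choose product coordinates $x = (z,y)$ centered at $(0,y_0)$. Let $\chi$ be a cutoff function equal to $1$ near this point and supported in a small coordinate ball, and put $\psi = \chi\log|x|^2$. For a fixed small $\delta > 0$, the form $\omega_P + \delta\,\ddb\psi$ extends from $M \setminus E$ to a K\"ahler form $\omega_1$ on $M$. By Stokes's theorem, $\int_K(\omega_1^N - \pi^*\omega_P^N) = -(2\pi\delta)^N < 0$. We can therefore add to $\omega_1$ the pullback of a nonnegative $(1,1)$-form compactly supported in $\{|z| < 1\} \subset \C$ to obtain a K\"ahler form $\omega_0$ such that
$$\int_K(\omega_0^N - \pi^*\omega_P^N) = 0, \quad \omega_0 = \pi^*\omega_P \text{ outside } K.$$
Write $\pi^*\omega_P^N = G\omega_0^N$. Then $G$ is smooth and nonnegative, and it vanishes exactly on $E$. Away from $E$ we have $\ddb\log G = \Ric(\omega_0) \geq -C\omega_0$.

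For integers $L \geq 3$, let $M_L$ be the closed manifold obtained by replacing $\C$ with $\C/L(\Z + i\Z)$ in this construction. It contains $K$, and $\omega_0$ and $G$ are defined on it. Put $G_L = (LG + 1)/(L+1)$. Then $G_L > 0$, and $G_L - 1$ is supported in $K$ and has integral zero. By the convexity of $t \mapsto \log(Le^t + 1)$, we also have $\ddb\log G_L \geq -C\omega_0$. Here and below, $C$ is independent of $L$. Yau's theorem provides K\"ahler forms $\omega_L = \omega_0 + \ddb\phi$ on $M_L$, where $\phi = \phi_L$, with
$$\omega_L^N = G_L\omega_0^N, \quad \int_K \phi\,\omega_0^N = 0.$$

Multiply $\omega_0^N - \omega_L^N = (1-G_L)\omega_0^N$ by $\phi|\phi|^{q-2}$ and integrate by parts over $M_L$. With norms and volumes taken with respect to $\omega_0$, this gives
$$\int_{M_L} \bigl|\nabla|\phi|^{q/2}\bigr|^2 \leq Cq\int_K |\phi|^{q-1} \quad \text{for all } q \geq 2.$$
Taking $q = 2$ and using the Poincar\'e inequality on $K$, we get $\|\phi\|_{L^2(K)} \leq C$. Because the right-hand side only involves $K$, Moser iteration with the Sobolev inequality of the fixed compact manifold with boundary $K$ then gives $\sup_K|\phi| \leq C$. Outside $K$ we have $\omega_L^N = \omega_0^N$, so $\Delta_{\omega_0}\phi \geq 0 \geq \Delta_{\omega_L}\phi$ by the arithmetic-geometric mean inequality. By the maximum principle, $|\phi| \leq C$ on all of $M_L$.

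The curvature of $\omega_0$ is uniformly bounded and $\Ric(\omega_L) \leq C\omega_0$. The Aubin-Yau inequality \cite{Siu} therefore gives $\Delta_{\omega_L}\log\tr_{\omega_0}\omega_L \geq -C_1\tr_{\omega_L}\omega_0$ for a uniform constant $C_1$. At a maximum point of $\log\tr_{\omega_0}\omega_L - (C_1+1)\phi$ it follows that $\tr_{\omega_L}\omega_0 \leq C$, and hence $\tr_{\omega_0}\omega_L \leq G_L(\tr_{\omega_L}\omega_0)^{N-1} \leq C$. Since $\phi$ is bounded, $\omega_L \leq C\omega_0$ everywhere. On compact subsets of $M \setminus E$, the functions $G_L$ are uniformly positive and uniformly smooth. The Evans-Krylov and Schauder estimates \cite{Siu} then bound all derivatives of $\phi_L$ on these sets. A subsequence converges to a bounded smooth function $\phi_\infty$ on $M \setminus E$ such that $\omega_* = \omega_0 + \ddb\phi_\infty$ is K\"ahler with $\omega_*^N = \omega_P^N$.

For $z \neq 0$ we have $\omega_*|_{\{z\}\times Y} = \omega_Y + \ddb(\delta\psi + \phi_\infty)$. As $z \to 0$, the oscillation of $\psi$ on $\{z\} \times Y$ tends to infinity, while $\phi_\infty$ stays bounded. So for small $z$ this form differs from $\omega_Y$, which is the only Ricci-flat form in its class.
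\end{proof}

\begin{proof}[Proof of Theorem \ref{incomplete}]
For $m = 1$, pull back $\omega_*$ by $(z,y) \mapsto (e^z,y)$. For $m \geq 2$, pull back $\omega_* + \omega_{\C^{m-1}}$ by the map
$$(z^1,\ldots,z^m,y) \mapsto (e^{z^1}, e^{-z^1}z^2, z^3,\ldots,z^m,y),$$
which has Jacobian determinant $1$. In both cases we obtain a Ricci-flat K\"ahler form on $\C^m \times Y$ whose restriction to some fiber is not Ricci-flat, and for $m \geq 2$ it has the required volume form. Holomorphic functions on $Y$ are constant, so every automorphism of $\C^m \times Y$ permutes the fibers. The fibers of a Ricci-flat product metric are Ricci-flat, so no automorphism turns our form into a product.
\end{proof}

We end by pointing out one case that our results leave open.

\begin{rk}
For $m = 1$, the volume form of the metric in Theorem \ref{incomplete} is $|e^z|^2(\omega_\C + \omega_Y)^{n+1}$. We do not know whether the equation $\omega^{n+1} = (\omega_\C + \omega_Y)^{n+1}$ has K\"ahler solutions on all of $\C \times Y$ that are not products up to an automorphism. By Theorem \ref{liouville}, any such solution is incomplete. By Proposition \ref{p:pole}, such solutions do exist on the complement of a single point.
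\end{rk}

\end{document}
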